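# Typical Denjoy–Carleman functions are sharply o-minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every map in a Denjoy–Carleman class of at most Gevrey growth, in particular in a quasianalytic Denjoy class, generates a sharply o-minimal structure after almost every perturbation by a small random entire function. All sets definable from the perturbed map, in any dimension and with arbitrary real parameters, then obey Bézout bounds that are polynomial in the degree. They also satisfy Wilkie's conjecture on rational points. No differential equation is assumed, and the map may be nowhere analytic. Neither the perturbation nor the growth condition can be omitted. The proof deforms the map into a polynomial of low degree without losing regular solutions of a given system of equations.

## 1. Introduction

Quantitative real algebraic geometry rests on Bézout's theorem: $n$ polynomial equations of degree at most $D$ in $n$ unknowns have at most $D^n$ regular solutions. More generally, a semialgebraic set given by a first-order formula with a fixed number of variables has polynomially many connected components, in terms of the number and the degrees of the polynomials involved.

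Khovanskii [Kh] extended Bézout's theorem to Pfaffian functions. Binyamini, Novikov, and Zak [BNZ1] axiomatized the resulting polynomial bounds under the name *sharp o-minimality*, and used them in [BNZ2] to prove Wilkie's conjecture. The transcendental examples of sharply o-minimal structures known to us all come from differential equations.

Without a differential equation, finiteness may survive while the bounds are lost. Restricted functions of a quasianalytic Denjoy–Carleman class generate an o-minimal structure [RSW]. But even an analytic arc can meet algebraic curves of degree $D$ in superpolynomially many points; see [GKP] and [CY, Remark 5.3].

Rainer [R1], building on [NSV], uses the Bang degree of a quasianalytic function as a substitute for the degree of a polynomial. He asks whether it also bounds the number of components of sections of definable sublevel sets. In [R2] he obtains polynomial Bézout bounds, and polylogarithmic bounds for rational points, for the graphs of certain random quasianalytic functions of one variable. Random power series had been treated by Comte and Yomdin [CY]. These results count the zeros of one equation in one unknown.

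Our aim is to treat arbitrary systems of equations and arbitrary first-order formulas.

### 1.1. Sharp o-minimality of typical functions

Let $I=[-1,1]$, and let $\mu=(\mu_j)_{j\ge1}$ be a *weight*, that is, $0<\mu_1\le\mu_2\le\cdots$. We call $f_0\in C^\infty(I^m,\mathbb R^l)$ *$\mu$-smooth* if $\|\partial^\alpha f_0\|\le\mu_1\cdots\mu_{|\alpha|}$ for all $\alpha$. We assume that, for some $a\ge1$,
$$\mu_j\le a\,j^a,\qquad j\ge1. \tag{1.1}$$
This covers the analytic weight $\mu_j=j$, the quasianalytic Denjoy weights such as $\mu_j=j\log(ej)$, and the Gevrey weights. We perturb $f_0$ by a multiple of the entire map
$$\xi(x)=\sum_{\alpha\in\mathbb N^m}\xi_\alpha\frac{x^\alpha}{\alpha!},$$
where the $\xi_\alpha$ are independent and uniformly distributed in $[-1,1]^l$.

For $f:I^m\to\mathbb R^l$, let $\mathbb R_f$ be the expansion of the real field by the graph of $f$. A set is *$(F,D)$-definable from $f$* if it is given by a prenex formula with at most $F$ variables, free or bound, and at most $D$ atomic conditions. Each condition either says that a tuple of variables lies on the graph of $f$, or has the form $P=0$ or $P>0$ for a real polynomial $P$ of degree at most $D$.

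The following is our main result. The terminology of its first part is recalled in Section 3.

**Theorem 1.1.** *Let $\mu$ satisfy (1.1), let $f_0:I^m\to\mathbb R^l$ be $\mu$-smooth, let $0<b\le1/e$, and put $f=f_0+b\xi$.*

1. *Almost surely, $\mathbb R_f$ is sharply o-minimal, with sharp cell decomposition and sharp derivatives.*
2. *With probability at least $1-b$, simultaneously for all $F$ and $D$, every set that is $(F,D)$-definable from $f$ is a union of at most*
$$\bigl(D+\log(1/b)\bigr)^{C_F}$$
*cells. The exponent $C_F$ depends only on $F,m,l,a$.*

The coefficients in the formulas may be chosen after $f$, and may be tuned to it with arbitrary precision. This uniformity is the main difficulty.

Condition (1.1) is necessary; see Appendix A. So are the perturbation and the term $\log(1/b)$.

**Example 1.2.** The function $f_0(x)=\frac12+\frac12e^{-N}\sin Nx$ is $\mu$-smooth for $\mu_j=j$, and $\|f_0\|\ge\frac12$. Let $b=e^{-N-2}$. For every value of $\xi$, including $\xi=0$, the set $\{|f_0+b\xi|\le\frac12\}$ has at least $N/\pi-1$ components.

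### 1.2. Rational points

Let $X^{\rm trans}$ be what remains of $X\subseteq\mathbb R^n$ after removing all connected semialgebraic subsets of positive dimension. If $X$ is definable in an o-minimal structure, then $X^{\rm trans}$ contains $O_\epsilon(H^\epsilon)$ rational points of height at most $H$ [PW]. In $\mathbb R_f$ we obtain the polylogarithmic bound that Wilkie conjectured for the real exponential field.

**Corollary 1.3.** *In the setting of Theorem 1.1, the following holds almost surely. If $X$ is $(F,D)$-definable from $f$ and $H\ge3$, then $X^{\rm trans}$ contains at most $(D+\log H)^{C(F,f)}$ rational points of height at most $H$.*

### 1.3. Sublevel sets and the Bang degree

The Bang degree $\mathbf d_\mu(b)$ is the supremum of all $n$ with $\sum_{j_0<j\le n}1/\mu_j<e$, where $j_0=\lceil\log(1/b)\rceil$. It is finite for quasianalytic weights, and $\mathbf d_\mu(b)\ge\log(1/b)$.

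By Example 1.2, the weight and the size of a function do not bound the number of components of its sublevel sets. The question from [R1] does have a positive answer after a small perturbation.

**Corollary 1.4.** *In the setting of Theorem 1.1, the following holds with probability at least $1-b$. Let $K\subseteq I^m$ be $(F,D)$-definable from $f=(f_1,\dots,f_l)$. For every $t$ and every affine subspace $P$, the set $\{x\in K\cap P:|f_1(x)|\le t\}$ has at most $(D+\mathbf d_\mu(b))^{C_F}$ components.*

### 1.4. New sharply o-minimal structures

**Corollary 1.5.** *There is a sharply o-minimal structure generated by a quasianalytic function that is nowhere analytic. There are two sharply o-minimal structures without a common o-minimal expansion.*

*Proof.* For the first claim, take a nowhere analytic $f_0$ in the Denjoy class of $\mu_j=j\log(ej)$; see [J]. For the second, let $f_0$ be a small multiple of the Gevrey function $e^{-1/x^2}\sin(1/x)$. Almost surely, both $f_0+b\xi$ and $b\xi$ generate sharply o-minimal structures. A common expansion defines the zero set of $f_0$. ∎

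For ordinary o-minimality, these phenomena were found in [RSW].

### 1.5. Periodic points

Our Bézout bound is also explicit in the number of unknowns, which gives the following application.

**Corollary 1.6.** *In the setting of Theorem 1.1, let $m\ge l$, and regard $f$ as a family of maps $f(\cdot,c):I^l\to\mathbb R^l$ with $c\in I^{m-l}$. Almost surely there is $C$ such that, for every $c$ and every $n\ge2$, the map $f(\cdot,c)$ has at most $e^{Cn\log n}$ isolated points of period $n$.*

Kaloshin and Hunt [KH] obtained the bound $\exp(Cn^{1+\delta})$ for a single prevalent diffeomorphism of finite smoothness. Corollary 1.6 requires more regularity, and it has no exceptional parameter values.

### 1.6. The method and related work

We expand $f$ in a series of polynomials and remove the summands one at a time, from the top. Some solutions of a given system may be extremely sensitive to this change. A Sard-type lemma shows that, outside a thin semialgebraic set, the number of independent sensitive directions is bounded in terms of the number of parameters. We freeze that many solutions by interpolation, and then all the others survive.

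The thin set is a variant of the generalized critical values of [KOS]. Combining semialgebraic estimates with polynomial approximation is Yomdin's approach to quantitative transversality [YC]. Interpolation along solutions appears in [KH], and Kergin interpolation is used for random zeros in [GS] and [AL]. The passage to arbitrary formulas draws on Wilkie's theorem of the complement [W], on Gabrielov's limit sets [Ga], and on the use of connected components in [BV]. O-minimality for Baire-generic smooth functions, without bounds, is due to Grigoriev [Gr] and Le Gal [LG].

### 1.7. Organization of the paper

Sections 2 and 3 contain the definitions and the results we quote. In Section 4 we state two general theorems and deduce the results above. The first theorem is proved in Sections 5 and 6, the second in Sections 7–9. Appendix A shows that (1.1) is needed.

### 1.8. Notation

The integers $m,l$ are fixed, and all constants may depend on them. We write $O_F(1)$ for a number, and $\operatorname{poly}_F$ for a polynomial, that depends on $F$.

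For $g:I^m\to\mathbb R^l$, put $\|g\|=\max_i\sup|g_i|$. Let $\mathcal P_k$ be the space of polynomial maps $I^m\to\mathbb R^l$ of degree at most $k$. The monomial coefficients give it a Euclidean norm $|\cdot|$ and a Lebesgue measure. Markov's inequality yields
$$\|\partial^\alpha g\|\le k^{2|\alpha|}\|g\|,\qquad g\in\mathcal P_k. \tag{1.2}$$
A set is *compatible* with $X$ if it is contained in $X$ or disjoint from $X$. It is compatible with a family if it is compatible with each member.

## 2. Random series, terms, and their size

### 2.1. Random series

**Definition 2.1** (Type of a random series). Let $0<\theta\le1$, $\kappa\ge1$, and $\nu\ge2$. A series $f=\sum_{k\ge0}h_k$ of independent random elements $h_k\in\mathcal P_k$ has *type* $(\theta,\kappa,\nu)$ if, for all $k$:

1. $\mathbb E\|h_k\|\le\exp(\nu-k^\theta)$;
2. $s_k:=h_0+\dots+h_k$ has a density on $\mathcal P_k$ bounded by $\exp((\nu+k)^\kappa)$.

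By (1.2), such a series converges almost surely in $C^\infty(I^m,\mathbb R^l)$. Both conditions persist when $\nu$ is increased. The Bargmann–Fock Gaussian field is one example, and the next lemma gives the one we need.

**Lemma 2.2.** *The map $f_0+b\xi$ of Theorem 1.1 is a random series of type $(\frac1{2a},\,m+3,\,\log(1/b)+C)$, where $C=C(a)$.*

*Proof.* The periodic map $f_0(\cos t_1,\dots,\cos t_m)$ is Gevrey of order $a$, with constants depending only on $a$ and $m$. Its Fourier coefficients are therefore $O(\exp(-c|\alpha|^{1/a}))$. Grouping the Chebyshev expansion of $f_0$ by total degree gives $f_0=\sum p_k$, with $p_k\in\mathcal P_k$ and $\|p_k\|\le C'\exp(-k^{1/(2a)})$.

Put $h_k=p_k+b\sum_{|\alpha|=k}\xi_\alpha x^\alpha/\alpha!$. Then $\|h_k\|\le\|p_k\|+m^k/k!$, which gives (1). The density of $s_k$ is at most
$$\prod_{|\alpha|\le k}\Bigl(\frac{\alpha!}{2b}\Bigr)^l\le\exp\bigl(l(k+1)^m(k^2+\log(1/b))\bigr),$$
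which gives (2). ∎

### 2.2. Terms

Let $\sigma(t)=2t/(1+t^2)$. Acting on each coordinate, it maps $\mathbb R^m$ onto $I^m$. For $g\in C^\infty(I^m,\mathbb R^l)$, the map $g^\sigma=g\circ\sigma$ is smooth on all of $\mathbb R^m$.

**Definition 2.3** (Terms). A *term* in $n$ variables is a real polynomial $\tau$ in $x_1,\dots,x_n$ and in symbols $G_{i,\alpha,\iota}$, where $1\le i\le l$, $\alpha\in\mathbb N^m$, and $\iota\in\{1,\dots,n\}^m$. We obtain $\tau[g]\in C^\infty(\mathbb R^n)$ by substituting
$$G_{i,\alpha,\iota}=(\partial^\alpha g_i^\sigma)(x_\iota),\qquad x_\iota=(x_{\iota_1},\dots,x_{\iota_m}).$$
A *system* is an $n$-tuple $\tau$ of terms in $n$ variables. A zero of $\tau[g]$ is *regular* if the Jacobian determinant does not vanish there.

Terms are differentiated formally, by the chain rule.

**Definition 2.4** (Size). A term in $n$ variables has *size at most $D$* if $n\le D$, its degree is at most $D$, and it is computed by a program of at most $D$ additions and multiplications. The inputs of the program are real constants, variables, and symbols with $|\alpha|\le D$. Intermediate results may be reused. A system has size at most $D$ if each of its terms does.

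A polynomial of degree $D$ in $x_1,\dots,x_n$ has size $\operatorname{poly}_n(D)$. We count operations because high derivatives of implicit functions have many monomials but short programs.

**Lemma 2.5.** *Let all given terms have size at most $D$.*

1. *A first derivative of a term has size $O(D)$. In $n$ variables, $\partial^\beta\tau$ has size $\operatorname{poly}_n(D+|\beta|)$.*
2. *Let $\tau=(\tau_1,\dots,\tau_k)$ be terms in $(x,y)\in\mathbb R^n\times\mathbb R^k$, and let $J=\det\partial_y\tau$. For $\beta\ne0$ there is a term $\tau_\beta$ of size $\operatorname{poly}_{n+k}(D+|\beta|)$ such that*
$$J[g]^{2|\beta|-1}\,\partial^\beta y_1=\tau_\beta[g]$$
*along every smooth local solution $y(x)$ of $\tau[g]=0$ with $J[g]\ne0$.*

*Proof.* (1) Differentiate all intermediate results of the program by Leibniz's rule. A derivative of order $r$ of a symbol is a linear combination of at most $(r+1)^m$ symbols. Degrees do not increase.

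(2) Put $\tau_{\alpha\lambda}=\partial_x^\alpha\partial_y^\lambda\tau/(\alpha!\lambda!)$. Write the Taylor series of the solution at $x$ as $y(x+J^2X)=y(x)+JZ(X)$. The equation becomes
$$Z=-\operatorname{adj}(\partial_y\tau)\sum_{2|\alpha|+|\lambda|\ge2}\tau_{\alpha\lambda}\,J^{2|\alpha|+|\lambda|-2}X^\alpha Z^\lambda .$$
Starting from $Z=0$, iterate this equation $r=|\beta|$ times modulo degree $r+1$. This computes $Z$ to order $r$ with $\operatorname{poly}_{n+k}(D+r)$ operations.

Let $\delta$ bound the degrees of $J$ and of all $\operatorname{adj}(\partial_y\tau)\tau_{\alpha\lambda}$. By induction, the coefficients of order $s$ in each iterate are terms of degree at most $(2s-1)\delta$. Finally, the coefficient of $X^\beta$ in $Z_1$ is $J^{2|\beta|-1}\partial^\beta y_1/\beta!$. ∎

## 3. O-minimal structures

All structures expand the real field, and definability allows real parameters. We use cell decomposition, definable choice, and dimension theory as in [D1].

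**Definition 3.1** (Sharp o-minimality [BNZ1], [BNZ2]). An o-minimal structure is *sharply o-minimal* if its definable sets are exhausted by collections $\Omega_{F,D}$, increasing in the *format* $F\ge1$ and the *degree* $D\ge1$, with the following properties.

1. If $X\subseteq\mathbb R^n$ is in $\Omega_{F,D}$, then $n\le F$. Its complement and its projection to $\mathbb R^{n-1}$ are in $\Omega_{F,D}$. The sets $X\times\mathbb R$ and $\mathbb R\times X$ are in $\Omega_{F+1,D}$.
2. If finitely many sets $X_i\subseteq\mathbb R^n$ are in $\Omega_{F,D_i}$, then their union and intersection are in $\Omega_{F,\sum D_i}$.
3. The zero set of a polynomial of degree at most $D$ in $n$ variables is in $\Omega_{n,D}$.
4. A subset of $\mathbb R$ in $\Omega_{F,D}$ has at most $\operatorname{poly}_F(D)$ components.

Here the polynomials may depend on the structure. Some versions of the definition allow the format to grow by one in more of these operations; they follow from this one.

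**Definition 3.2** (Sharp cell decomposition and sharp derivatives). The structure has *sharp cell decomposition* if any $k$ subsets of $\mathbb R^n$ in $\Omega_{F,D}$ admit a compatible cylindrical decomposition into $\operatorname{poly}_F(kD)$ cells, each in $\Omega_{O_F(1),\operatorname{poly}_F(D)}$.

It has *sharp derivatives* if, for every function $\varphi$ with graph in $\Omega_{F,D}$, the graph of $\partial^\beta\varphi$ is in $\Omega_{O_F(1),\operatorname{poly}_F(D+|\beta|)}$. The derivative is taken on the open set where $\varphi$ is of class $C^{|\beta|}$.

We quote four results.

**Theorem 3.3** ([BNZ2]). *In a sharply o-minimal structure with sharp cell decomposition and sharp derivatives, let $X\in\Omega_{F,D}$. Then $X^{\rm trans}$ contains at most $\operatorname{poly}_F(D+\log H)$ rational points of height at most $H$.*

**Theorem 3.4** ([W]). *Expand the real field by $C^\infty$ functions defined on whole Euclidean spaces. Suppose that, for each quantifier-free formula, the sets it defines have a number of components bounded independently of the parameters. Then the expansion is o-minimal.*

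**Theorem 3.5** ([D2]). *In an o-minimal structure, let $A_j$ be compact sets from finitely many definable families, converging to $A$ in the Hausdorff metric. Then $A$ is definable, and $\dim A\le\max_j\dim A_j$.*

We regard the empty set as an isolated point for Hausdorff convergence. Every uniformly bounded sequence of compact sets has a convergent subsequence.

**Theorem 3.6** (A consequence of [BPR, Theorem 14.16]). *Let a subset of $\mathbb R$ be defined by a prenex formula with at most four blocks of quantifiers, $N$ variables, and $s\ge2$ real polynomials of degree at most $\delta\ge2$. Then it is a union of at most $(s\delta)^{CN^4}$ points and intervals, where $C$ is absolute.*

## 4. Reduction to polynomials and Bézout bounds

### 4.1. The reduction theorem

**Definition 4.1** (Reducible maps). Let $\nu\ge2$ and $\gamma\ge1$. A map $f\in C^\infty(I^m,\mathbb R^l)$ is *$(\nu,\gamma)$-reducible* if the following holds for all $D\ge2$, all $N\in\mathbb N$, and all systems $\tau$ of size at most $D$. If $\tau[f]$ has at least $N$ regular zeros, then so does $\tau[g]$ for some polynomial map $g$ of degree at most $(\nu+D)^\gamma$.

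**Theorem 4.2.** *There is $\gamma=\gamma(\theta,\kappa)$ such that a random series of type $(\theta,\kappa,\nu)$ is $(\nu,\gamma)$-reducible with probability at least $1-e^{-\nu}$. In particular, it is almost surely $(\nu',\gamma)$-reducible for some $\nu'$.*

### 4.2. Bézout bounds

**Proposition 4.3.** *Let $f$ be $(\nu,\gamma)$-reducible. There is $C=C(\gamma)$ with the following properties.*

1. *For a system $\tau$ of size at most $D$ in $n$ variables, $\tau[f]$ has at most $(\nu+D)^{Cn}$ regular zeros.*
2. *For a term $\tau$ of size at most $D$ in $n$ variables, $\{\tau[f]=0\}$ has at most $(\nu+D)^{Cn}$ components.*

*Moreover, $\mathbb R_f$ is o-minimal.*

*Proof.* (1) Let $g\in\mathcal P_k$. Multiplication by $\prod_j(1+x_j^2)^{mD(k+D)}$ turns each $\tau_i[g]$ into a polynomial of degree at most $3mnD(k+D)$, and it preserves regular zeros. Apply Bézout's theorem with $k\le(\nu+D)^\gamma$.

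(2) For $R>0$, consider the term
$$\rho(x,t)=\tau(x)^2+(|x|^2+t^2-R^2)^2. \tag{4.1}$$
The function $\rho[f]$ is nonnegative and proper. Its zero set is nowhere dense and projects onto $\{\tau[f]=0,\ |x|\le R\}$.

Suppose this zero set is a disjoint union of $N$ nonempty compact sets, and choose disjoint compact neighborhoods of them. If $c$ is a sufficiently small regular value of $\nabla\rho[f]$, then $\rho[f]-\langle c,\cdot\rangle$ has an interior minimum in each neighborhood. These minima are regular zeros of the system $\nabla\rho-c$, which has size $O(D)$. So (1) bounds $N$ independently of $R$. Now let $R\to\infty$.

The maps $f$ and $f^\sigma$ generate the same structure. A quantifier-free formula in $f^\sigma$ defines a finite union of projections of zero sets of terms, whose number and sizes do not depend on the parameters. Hence Theorem 3.4 applies. ∎

*Proof of Corollary 1.6.* By Lemma 2.2 and Theorem 4.2, $f$ is almost surely reducible. Write $c=\sigma(c')$ and consider the equations
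$$f^\sigma(x^i,x')=\sigma(x^{i+1})\quad(i\in\mathbb Z/n),\qquad x'=c'.$$
Clearing denominators and summing squares gives one term of size $O(n)$ in $O(n)$ variables. The set of points of period $n$ is a continuous image of its zero set. Apply Proposition 4.3(2). ∎

### 4.3. Arbitrary formulas

**Theorem 4.4.** *Let $f$ be $(\nu,\gamma)$-reducible. Then $\mathbb R_f$ is sharply o-minimal, with sharp cell decomposition and sharp derivatives. Every set that is $(F,D)$-definable from $f$ lies in $\Omega_{O_F(1),\operatorname{poly}_F(D)}$ and is a union of at most $(\nu+D)^{C(F,\gamma)}$ cells.*

Theorem 1.1 follows from Lemma 2.2 and Theorems 4.2 and 4.4. Corollary 1.3 then follows from Theorem 3.3, and Corollary 1.4 is a special case of Theorem 1.1(2).

## 5. Deformation of regular zeros

### 5.1. Setup

Fix $D\ge2$. The programs for a system of size at most $D$ have at most $2D^2$ inputs in total. Replace the constants among them by a parameter $p\in\mathbb R^{2D^2}$, and call the resulting family $(\tau_p)$ a *shape*. There are at most $\exp(D^C)$ shapes. In this section, $C$ depends only on $m,l$, and the shape is fixed. Put
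$$M=2D^2+2,\qquad q=2D^2(D+2)M,\qquad E=\mathcal P_q,\qquad d=\dim E\le D^C.$$

Let $g$ be a polynomial map, and let $x$ be a regular zero of $\tau_p[g]$, with Jacobian determinant $J$. Put
$$\phi(p,g,x)=1+|x|^2+J^{-2}.$$
For a polynomial map $w$, let $x(s)$ be the zero of $\tau_p[g+sw]$ that continues $x$ for small $s$. Define
$$\omega_x(w)=\frac{d}{ds}\Big|_{s=0}\log\phi(p,g+sw,x(s)).$$
This is a linear form in $w$, which also depends on $p$ and $g$.

The *nodes* of $x$ are the points $\sigma(x_\iota)\in I^m$ for the symbols that occur in the shape. There are at most $2D^2$ of them. If all derivatives of $w$ of order at most $D+1$ vanish at these nodes, then $x(s)$ and $J$ are constant in $s$, and so $\omega_x(w)=0$.

### 5.2. Interpolation

**Lemma 5.1.** *Let $h\in\mathcal P_k$ with $k\ge1$, and let at most $M$ regular zeros of $\tau_p[g]$ be given. There is $w\in E$ such that $\omega_x(w-h)=0$ for each of them, and*
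$$|w|\le le^{2m}k^{2q}\|h\|.$$

*Proof.* List each node of the given zeros $D+2$ times, and extend the list arbitrarily to $z^0,\dots,z^q\in I^m$. Let $w$ be the Kergin interpolant
$$w(z)=\sum_{j=0}^q\int d^jh\Bigl(\sum_{i=0}^jt_iz^i\Bigr)(z-z^0,\dots,z-z^{j-1})\,dt,$$
where the $j$-th integral is over the standard simplex of volume $1/j!$. At a point listed $r$ times, $w$ and $h$ have the same derivatives of order less than $r$; see [Ke], [MM]. This proves the first claim.

By (1.2), in each component the coefficients of the $j$-th summand have absolute sum at most $(2m)^jk^{2j}\|h\|/j!$. Summing gives the bound. ∎

### 5.3. The exceptional set

Fix $k\ge q$ and $v,h\in\mathcal P_k$. We consider the maps $u+v+th$, with $u\in E$ and $t\in\mathbb R$.

For $A\ge1$, let $\mathcal B_A$ be the set of all $u\in E$ for which there are $p$, $t$, and regular zeros $x^1,\dots,x^M$ of $\tau_p[u+v+th]$ such that
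$$\Bigl|\sum_{i=1}^M\lambda_i\,\omega_{x^i}|_E\Bigr|\ge A|\lambda|\qquad\text{for all }\lambda\in\mathbb R^M. \tag{5.1}$$
These sets form a decreasing semialgebraic family. Put
$$\mathcal B=\mathcal B(v,h)=\bigcap_{A\ge1}\overline{\mathcal B_A}.$$
This set does not depend on $p$.

**Lemma 5.2.** *The semialgebraic set $\mathcal B$ has empty interior.*

*Proof.* Suppose that $\mathcal B$ contains an open ball $U$. Then $\{(u,A):u\in\mathcal B_A\}$ is dense in $U\times(1,\infty)$. On this set, choose witnesses $p,t,x^1,\dots,x^M$ as semialgebraic functions of $(u,A)$. By cell decomposition, after shrinking $U$, they are defined and of class $C^1$ on $U\times(A_0,\infty)$ for some $A_0$. Evaluate $\phi$ along the witnesses to obtain semialgebraic functions
$$\phi_i(u,A)=\phi(p,u+v+th,x^i)\ge1.$$

Fix $(u,A)$. By (5.1), the map $\omega=(\omega_{x^i})_i:E\to\mathbb R^M$ satisfies $|\omega(w)|\ge A|w|$ on the $M$-dimensional space $(\ker\omega)^\perp$. The pair $(p,t)$ has only $M-1$ coordinates. Hence this space contains a unit vector $w$ along which the $u$-derivative of $(p,t)$ vanishes. By the chain rule, $\partial_w\log\phi_i=\omega_{x^i}(w)$. Therefore
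$$\max_{i,j}|\partial_{u_j}\log\phi_i(u,A)|\ge A/\sqrt{Md}.$$

The conditions $\pm\partial_{u_j}\phi_i\ge A\phi_i/\sqrt{Md}$ are semialgebraic. By another cell decomposition, after shrinking $U$ and increasing $A_0$, one of them holds throughout $U\times(A_0,\infty)$. Integrating in the $j$-th direction, we find fixed $u,u'\in U$ and $c>0$ with
$$|\log\phi_i(u',A)-\log\phi_i(u,A)|\ge cA,\qquad A>A_0.$$
But the left side is $O(\log A)$, because semialgebraic functions grow at most polynomially. ∎

**Lemma 5.3.** *For $R\ge1$ and $\epsilon>0$, the set of all $u\in[-R,R]^d$ with $\operatorname{dist}(u,\mathcal B)\le\epsilon$ has measure at most $k^{D^C}R^d\epsilon$.*

*Proof.* A point $u'$ lies in $\mathcal B$ if and only if, for all $A\ge1$, there is $u''\in\mathcal B_A$ with $A|u'-u''|\le1$. Thus each set
$$\mathcal B^{(i)}=\mathcal B+\bigl([-\epsilon,\epsilon]^i\times\{0\}^{d-i}\bigr),\qquad 0\le i\le d,$$
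is defined by a formula with the four blocks
$$\exists u'\quad\forall A\quad\exists(u'',p,t,x^1,\dots,x^M)\quad\forall\lambda.$$
The formula has at most $D^C$ variables and atomic conditions.

Each symbol, evaluated at $u''+v+th$, is a rational function of degree $O(k)$. Arithmetic operations at most add the degrees of rational functions, and differentiation at most doubles them. After clearing denominators, all polynomials in the formula therefore have degree at most $k\exp(D^C)$. By Theorem 3.6, every line meets $\mathcal B^{(i)}$ in at most $\Theta\le k^{D^C}$ points and intervals.

A line parallel to the $(i+1)$-st axis then meets $\mathcal B^{(i+1)}\setminus\mathcal B^{(i)}$ in length at most $2\epsilon\Theta$. By Lemma 5.2, $\mathcal B^{(0)}$ has measure zero. Fubini's theorem bounds the measure of $\mathcal B^{(d)}\cap[-R,R]^d$ by $2d\epsilon\Theta(2R)^{d-1}$. This set contains the one in the statement. ∎

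### 5.4. Removing one summand

**Proposition 5.4.** *Let $L>0$ satisfy $L\ge le^{2m}k^{2q}\|h\|$, and suppose that the closed ball $\overline B(u_0,2L)\subseteq E$ misses $\mathcal B(v,h)$. Let $p$ be arbitrary. If $\tau_p[u_0+v+h]$ has at least $N$ regular zeros, then so does $\tau_p[u_1+v]$ for some $u_1\in\overline B(u_0,2L)$.*

*Proof.* By compactness, there are $A$ and an open set $U\supseteq\overline B(u_0,2L)$ disjoint from $\mathcal B_A$. Let $\mathcal X$ consist of all $(u,t,x^1,\dots,x^N)$ such that $u\in U$ and each $x^j$ is a regular zero of $\tau_p[u+v+th]$. This is a manifold with local coordinates $(u,t)$. Write $\omega_j=\omega_{x^j}$.

We claim that at each point of $\mathcal X$ there is $w\in E$ with
$$|w|\le L,\qquad|\omega_j(w-h)|\le2\sqrt M\,AL\quad(1\le j\le N). \tag{5.2}$$

First we find a set $\mathcal I$ of at most $M-1$ indices such that every $\omega_j|_E$ lies within $\sqrt M A$ of the span of the $\omega_i|_E$, $i\in\mathcal I$. If the forms span a space of dimension less than $M$, take a basis. Otherwise choose $M-1$ of them that span a parallelepiped of maximal volume, and let $j\notin\mathcal I$. Since $u\notin\mathcal B_A$, the forms indexed by $\mathcal I\cup\{j\}$ violate (5.1) for some unit vector $\lambda$. One coordinate of $\lambda$ has modulus at least $1/\sqrt M$, so one of these forms is within $\sqrt MA$ of the span of the others. By maximality of the volume, this distance is smallest for $\omega_j|_E$.

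Now apply Lemma 5.1 to the zeros indexed by $\mathcal I$ to get $w$, and to those indexed by $\mathcal I\cup\{j\}$ to get $w_j$. Then $\omega_i(w-w_j)=0$ for $i\in\mathcal I$. Hence
$$|\omega_j(w-h)|=|\omega_j(w-w_j)|\le\sqrt MA\,|w-w_j|\le2\sqrt M\,AL,$$
which proves (5.2).

The conditions $|w|<2L$ and $|\omega_j(w-h)|<3\sqrt MAL$ are convex in $w$ and open on $\mathcal X$. A partition of unity gives a smooth map $w:\mathcal X\to E$ that satisfies them everywhere. Follow the vector field
$$\dot u=w,\qquad\dot t=-1,$$
starting at $(u_0,1)$ with the given zeros.

For times at most $1$, we have $u\in\overline B(u_0,2L)$. Moreover, $\log\phi(p,u+v+th,x^j)$ has derivative $\omega_j(w-h)$, so it stays bounded. Thus the zeros stay bounded and their Jacobians stay away from $0$. The trajectory remains in a compact subset of $\mathcal X$, and so it reaches $t=0$.

The zeros remain distinct. Indeed, by the implicit function theorem, the set of times at which two of them coincide is both open and closed. ∎

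The number $A$ has disappeared from the conclusion. This is why the qualitative Lemma 5.2 suffices.

## 6. Proof of the reduction theorem

We prove Theorem 4.2. Constants may now depend on $\theta$ and $\kappa$.

### 6.1. The good event

Put $\Lambda=2e^{2\nu}\sum_k\exp(-k^\theta/2)$. By Definition 2.1(1), the inequality
$$\sum_k\exp(k^\theta/2)\,\|h_k\|\le\Lambda \tag{6.1}$$
holds with probability at least $1-e^{-\nu}/2$.

Fix $D\ge2$, let $q,E,d$ be as in Section 5, and put $S=\nu+D$. By (1.2), condition (6.1) implies $s_q\in[-R,R]^d$ with $R=q^{2q}\Lambda$. For $k>q$ and a given shape, put
$$\mathcal B^k=\mathcal B(s_{k-1}-s_q,\,h_k),\qquad\epsilon_k=\exp(-k^\theta/4),\qquad L_k=le^{2m}k^{2q}\Lambda\exp(-k^\theta/2).$$

Let $\mathcal E_{D,k}$ be the event that $s_q\in[-R,R]^d$ and $\operatorname{dist}(s_q,\mathcal B^k)\le\epsilon_k$ for some shape. It is semialgebraic in $h_0,\dots,h_k$, hence measurable. The set $\mathcal B^k$ depends only on $h_{q+1},\dots,h_k$, which are independent of $s_q$. Lemma 5.3, Definition 2.1(2), and the count of shapes give
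$$\mathbb P(\mathcal E_{D,k})\le\exp(D^C)\exp((\nu+q)^\kappa)\,k^{D^C}R^d\epsilon_k\le k^{S^{C'}}\epsilon_k .$$

If $k>S^\gamma$, then $S<k^{1/\gamma}$ and $k>4^\gamma$. We can therefore choose $\gamma=\gamma(\theta,\kappa)$ so large that $S^\gamma\ge q$ and, for all $k>S^\gamma$,
$$\mathbb P(\mathcal E_{D,k})\le\exp(-k^\theta/8),\qquad2\sum_{j\ge k}L_j<\epsilon_k. \tag{6.2}$$
After increasing $\gamma$ again, we have
$$\sum_{D\ge2}\ \sum_{k>(\nu+D)^\gamma}\exp(-k^\theta/8)\le\sum_{D\ge2}e^{-\nu-D}\le e^{-\nu}/2.$$
So, with probability at least $1-e^{-\nu}$, (6.1) holds and none of the events $\mathcal E_{D,k}$ with $k>(\nu+D)^\gamma$ occurs. Fix such an outcome.

### 6.2. Descent

Let $\tau$ be a system of size at most $D$ such that $\tau[f]$ has at least $N$ regular zeros. Since $s_k\to f$ in $C^\infty$, the same is true of $\tau[s_k]$ for all large $k$.

We show by downward induction that, for every $k\ge\lfloor S^\gamma\rfloor$, there is $u_k\in E$ such that
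$$|u_k-s_q|\le2\sum_{j>k}L_j$$
and $\tau[u_k+s_k-s_q]$ has at least $N$ regular zeros. For large $k$, take $u_k=s_q$.

Suppose that $u_k$ exists and $k>S^\gamma$. By (6.2), the ball $\overline B(u_k,2L_k)$ lies within distance $\epsilon_k$ of $s_q$, so it misses $\mathcal B^k$. By (6.1), we may apply Proposition 5.4 with $v=s_{k-1}-s_q$, $h=h_k$, and $L=L_k$. It yields $u_{k-1}$.

For $k=\lfloor S^\gamma\rfloor$, the map $g=u_k+s_k-s_q$ has degree at most $(\nu+D)^\gamma$. Theorem 4.2 is proved. ∎

## 7. Limit sets

In Sections 7–9, $f$ is a fixed $(\nu,\gamma)$-reducible map, and we write $\tau$ for $\tau[f]$. By Proposition 4.3, $\mathbb R_f$ is o-minimal.

### 7.1. Definition and basic operations

**Definition 7.1** (Basic sets and limit sets). A *basic set of complexity $(F,D)$* is a coordinate projection of a compact set $\{\tau=0\}$, where $\tau$ is a term of size at most $D$ in at most $F$ variables. A *limit set of complexity $(F,D)$* is a Hausdorff limit of such basic sets.

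An object constructed from data of complexity $(F,D)$ is *controlled* if it has complexity $(O_F(1),\operatorname{poly}_F(D))$. A controlled family has $\operatorname{poly}_F(D)$ controlled members.

Basic sets of a given complexity lie in finitely many definable families. So limit sets are definable, by Theorem 3.5. By (4.1), at a controlled cost, the term defining a basic set may be taken nonnegative and proper, with nowhere dense zero set. We call this a *normal form*.

**Lemma 7.2.** *Consider limit sets of complexity $(F,D)$.*

1. *Each has at most $(\nu+D)^{CF}$ components.*
2. *Their Hausdorff limits are limit sets of the same complexity. In particular, so are the closures of their bounded increasing unions.*
3. *Unions of at most $D$ of them, linear images, and products and intersections of two are controlled limit sets.*

*Proof.* If a limit splits into $N$ disjoint nonempty compact sets, then so do the approximating sets, eventually. Thus (1) follows from Proposition 4.3. A diagonal argument gives (2).

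For unions, multiply the terms, after adding squares of unused variables to their normal forms. For products and linear images, use sums of squares. For intersections, let basic sets $A_j$ and $A'_j$ tend to $A$ and $A'$, and let $\delta_j$ be the sum of the two Hausdorff distances. The sets
$$\{a\in A_j:\ |a-a'|^2+t^2=\delta_j^2\text{ for some }a'\in A'_j,\ t\in\mathbb R\}$$
are controlled basic sets, and they tend to $A\cap A'$. ∎

Let $\chi:\mathbb R\to(-1,1)$ be the inverse of $s\mapsto s/(1-s^2)$, acting on each coordinate. The relation $s=\chi(x)$ means that $x(1-s^2)=s$ and $s^2\le1$. Exhausting a zero set by its intersections with balls, we obtain the following from Lemma 7.2(2).

**Lemma 7.3.** *Let $X$ be a projection of the zero set of a term of size at most $D$ in at most $F$ variables. Then $\overline{\chi(X)}$ is a controlled limit set.*

### 7.2. Generic coverings

**Lemma 7.4.** *Let $A\subseteq\mathbb R^n$ be a limit set of complexity $(F,D)$ with $\dim A\le e\le n$, and let $\pi:\mathbb R^n\to\mathbb R^e$ be linear. There is a controlled limit set $\Delta\subseteq\mathbb R^e$ with $\dim\Delta<e$ such that*
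$$\pi:A\setminus\pi^{-1}(\Delta)\to\mathbb R^e\setminus\Delta$$
*is a local homeomorphism.*

*Proof.* If $e=0$ or $A=\emptyset$, take $\Delta=\emptyset$. Otherwise we construct $\Delta$ in two parts.

*Local injectivity.* Let $T$ be the closure of $\{(a,a')\in A^2:\pi a=\pi a',\ a\ne a'\}$. Impose $|a-a'|\ge\epsilon$ and let $\epsilon\to0$; Lemma 7.2 shows that $T$ is a controlled limit set. So is
$$\Delta_1=\{\pi a:(a,a)\in T\}.$$
Over each open cell of a suitable decomposition of $\mathbb R^e$, the set $A$ is a finite disjoint union of continuous sections of $\pi$. Such cells miss $\Delta_1$, so $\dim\Delta_1<e$. Outside $\pi^{-1}(\Delta_1)$, the map $\pi|_A$ is locally injective.

*Openness.* For a term $\tau$ in normal form, $\{\tau=\epsilon\}$ tends to $\{\tau=0\}$ as $\epsilon\downarrow0$. Taking regular values, we can write $A=\lim\operatorname{pr}(\Sigma_j)$, where $\Sigma_j=\{\tau_j=\epsilon_j\}$ is a compact smooth hypersurface and $\tau_j$ is controlled.

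The critical points of $\pi\circ\operatorname{pr}$ on $\Sigma_j$ are given by the vanishing of a Gram determinant. So the critical values form a controlled basic set $\Delta_{2,j}$, and $\dim\Delta_{2,j}<e$ by Sard's theorem. Along a subsequence these sets converge to a limit set $\Delta_2$. By Theorem 3.5, $\dim\Delta_2<e$. Put $\Delta=\Delta_1\cup\Delta_2$.

Let $a\in A$ with $\pi a\notin\Delta$. Take any small open ball $B$ centered at $a$ such that $\pi$ is injective on $A\cap\overline B$. Choose an open ball $V$ centered at $\pi a$ whose closure misses $\Delta_2$ and $\pi(A\cap\partial B)$.

For large $j$, the set $V\cap\pi(\operatorname{pr}(\Sigma_j)\cap B)$ is nonempty. It is open, because $V$ misses $\Delta_{2,j}$. It is closed in $V$, because $\operatorname{pr}(\Sigma_j)$ misses $\partial B\cap\pi^{-1}(\overline V)$. Hence it equals $V$. In the limit, $V\subseteq\pi(A\cap\overline B)$. Thus $\pi|_A$ is open outside $\pi^{-1}(\Delta)$. ∎

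We will use the following observation. If $A\subseteq A'$, and the restrictions of $\pi$ to both sets are local homeomorphisms to $\mathbb R^e$ at $a\in A$, then $A$ is a neighborhood of $a$ in $A'$.

### 7.3. Cylinders

**Proposition 7.5.** *Let $\mathcal Z$ be a family of at most $D$ limit sets of complexity $(F,D)$ in $I^{n+1}$. There are controlled limit sets*
$$I^n=W_n\supseteq\dots\supseteq W_0\supseteq W_{-1}=\emptyset,\qquad Y_e\subseteq W_e\times I,$$
*with $\dim W_e\le e$ and $\dim Y_e\le e$, that have the following property. Over each connected set $C\subseteq W_e\setminus W_{e-1}$, the set $Y_e$ is the union of the graphs of continuous functions*
$$-1=\eta_0<\dots<\eta_r=1.$$
*These graphs, and the open bands between them, are compatible with $\mathcal Z$. Moreover, $r\le(\nu+D)^{C(F,\gamma)}$.*

*Proof.* Suppose that $W=W_e$ has been constructed. By repeated use of the good directions lemma [D1, Chapter 7], there is a linear map $\pi:\mathbb R^n\to\mathbb R^e$ with finite fibers on $W$.

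Apply Lemma 7.4 to $\pi'=\pi\times\mathrm{id}$ and to the sets $W\times I$ and $Z\cap(W\times I)$, for $Z\in\mathcal Z$. Let $\Delta'\subseteq\mathbb R^{e+1}$ be the union of the exceptional sets, and put
$$Y_e=\bigl((W\times I)\cap\pi'^{-1}(\Delta')\bigr)\cup\bigl(W\times\{-1,1\}\bigr).$$
Then $\dim Y_e\le e$. By the observation above, each $Z$ meets $(W\times I)\setminus Y_e$ in a relatively open and closed set.

Next apply Lemma 7.4 to $\pi$ and $W$, and also to $(x,y)\mapsto\pi x$ and the sets $Y_e$ and $Z\cap Y_e$. Let $\Delta''\subseteq\mathbb R^e$ be the union of the exceptional sets, and put $W_{e-1}=W\cap\pi^{-1}(\Delta'')$. This set has dimension less than $e$. Both $Y_e$ and $W_{e-1}$ are controlled limit sets, by Lemma 7.2.

Over $W\setminus W_{e-1}$, the projection $Y_e\to W$ is a proper local homeomorphism, hence a finite covering. There, each $Z\cap Y_e$ is open and closed in $Y_e$. Ordering the sheets over $C$ gives the functions $\eta_i$. The graphs and bands are connected, so they are compatible with $\mathcal Z$. The bound on $r$ follows from Lemma 7.2(1), applied to a fiber of $Y_e$. ∎

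## 8. Sharp o-minimality

### 8.1. The filtration

Let $(\Omega_{F,D})$ be the smallest increasing family of collections that satisfies Definition 3.1(1)–(3) and the following two rules.

- If $Z\subseteq I^n$ is a limit set of complexity $(F,D)$, then $\chi^{-1}(Z)\in\Omega_{F,D}$.
- If $X\in\Omega_{F,D}$, then every union of components of $X$ is in $\Omega_{F,D}$.

All these sets are definable in $\mathbb R_f$. We now also call members of $\Omega_{O_F(1),\operatorname{poly}_F(D)}$ controlled. By the axioms, a prenex formula with $O_F(1)$ variables and $\operatorname{poly}_F(D)$ controlled atomic conditions defines a controlled set.

The graph of $f$ is closed, and it is a projection of the zero set of a fixed term. By Lemma 7.3, it belongs to the filtration. Hence every set that is $(F,D)$-definable from $f$ is controlled, and the filtration exhausts the definable sets.

We say that a family $\mathcal Z$ of subsets of $I^n$ *supports* $X\subseteq\mathbb R^n$ if every connected subset of $(-1,1)^n$ that is compatible with $\mathcal Z$ is also compatible with $\chi(X)$.

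**Lemma 8.1.** *Every $X\subseteq\mathbb R^n$ in $\Omega_{F,D}$ is supported by a controlled family of limit sets.*

*Proof.* We use induction on $F$ and, for fixed $F$, downward induction on $n\le F$.

The sets supported by a fixed family are closed under Boolean operations and under taking unions of components. Since degrees add in Definition 3.1(2), $X$ is obtained by these operations from at most $D$ sets of the following four kinds. It suffices to support each of them.

- A set $\chi^{-1}(Z)$, with $Z$ a limit set of complexity $(F,D)$, is supported by $\{Z\}$.
- The zero set of a polynomial of degree at most $D$ is supported by the limit set from Lemma 7.3.
- For a product of $\mathbb R$ with a set in $\Omega_{F-1,D}$, take a supporting family for that set and multiply each member by $I$.
- For the projection of a set $X'\subseteq\mathbb R^{n+1}$ in $\Omega_{F,D}$, apply Proposition 7.5 to a family supporting $X'$. Let $C\subseteq(-1,1)^n$ be connected and compatible with all $W_e$. Then $C\times(-1,1)$ is partitioned into graphs and bands that are compatible with $\chi(X')$ and project onto $C$. So the $W_e$ support the projection of $X'$. ∎

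### 8.2. Cell decomposition

**Proposition 8.2.** *Any $k$ subsets of $\mathbb R^n$ in $\Omega_{F,D}$ admit a compatible cylindrical decomposition into at most $(k(\nu+D))^{C(F,\gamma)}$ cells. The cells are controlled, independently of $k$.*

*Proof.* We use induction on the dimension, starting with the trivial case $\mathbb R^0$. Let $X_1,\dots,X_k\subseteq\mathbb R^{n+1}$. The fiberwise boundaries
$$\Gamma_i=\{(x,y):y\in\partial\{y':(x,y')\in X_i\}\}$$
are controlled. For each pair $i,j$, apply Proposition 7.5 to a controlled family that supports both $X_i$ and $X_j$. This gives sets $W_e^{ij}$. By induction, decompose $\mathbb R^n$ compatibly with all $\chi^{-1}(W_e^{ij})$.

Let $C$ be one of the cells. For each pair $i,j$, the cylinder $C\times\mathbb R$ is partitioned into graphs and bands compatible with $X_i$ and $X_j$. Over $C$, the sets $\Gamma_i$ and $\Gamma_j$ are unions of some of these graphs. Therefore each $\Gamma_i$ consists of at most $(\nu+D)^{C(F,\gamma)}$ continuous graphs, and any two graphs from $\Gamma_1,\dots,\Gamma_k$ are equal or disjoint.

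Together these graphs cut $C\times\mathbb R$ into cells compatible with every $X_i$. Each cell is a component of some $\Gamma_i\cap(C\times\mathbb R)$ or of some $(C\times\mathbb R)\setminus(\Gamma_i\cup\Gamma_j)$. So it is controlled. ∎

Proposition 8.2 gives Definition 3.1(4), sharp cell decomposition, and the cell count in Theorem 4.4.

## 9. Sharp derivatives

The next proposition completes the proof of Theorem 4.4.

**Proposition 9.1.** *The filtration $\Omega$ has sharp derivatives.*

*Proof.* Let $U\subseteq\mathbb R^n$, and let $\varphi:U\to\mathbb R$ have graph $\Gamma\in\Omega_{F,D}$. We may assume that $U$ has interior points. Let $1\le|\beta|\le r$, and enlarge $D$ so that $r\le D$. Below, *generic* means outside a closed definable subset of $\mathbb R^n$ of dimension less than $n$. That subset need not be controlled. We pass to subsequences without further mention.

*Step 1: Approximation by regular solutions.* Apply Proposition 7.5 to a controlled family supporting $\Gamma$, and put $Y=Y_n$ and $S=\chi^{-1}(Y)$. A band cannot lie in a graph, so $(x,\varphi(x))\in S$ for generic $x\in U$. Since $\dim S\le n$, cell decomposition shows that $S$ and $\Gamma$ coincide near $(x,\varphi(x))$ for generic $x\in U$.

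Write $Y=\lim Y^j$ with controlled basic sets $Y^j$. After replacing them by small closed neighborhoods, we may assume $Y\subseteq Y^j$. The sets
$$S_j=\chi^{-1}(Y^j)\cap\overline B(0,j)$$
are controlled basic sets. They contain $S\cap\overline B(0,j)$, and they accumulate only on $S$.

Write $S_j$ as the projection to $(x,y_1)$ of $\{\tau_j(x,y)=0\}$, with $\tau_j$ in normal form. Choose $\epsilon_j>0$ such that the compact set $K_j=\{\tau_j\le\epsilon_j\}$ lies within $1/j$ of $\{\tau_j=0\}$. Choose a regular value $c_j$ of the map $(x,y)\mapsto\nabla_y\tau_j$ such that $|\langle c_j,y\rangle|<\epsilon_j/2$ on $K_j$. Put
$$N_j=\{(x,y)\in K_j:\nabla_y\tau_j=c_j\},\qquad J_j=\det\partial_y^2\tau_j.$$
Then $\dim N_j\le n$. By Sard's theorem, $J_j\neq0$ at all points of $N_j$ over generic $x$.

*Step 2: The limit of the derivatives.* Through each point of $N_j$ with $J_j\ne0$ passes a smooth local solution $y(x)$ of $\nabla_y\tau_j=c_j$. Let $T_j$ be the set of the triples $(x,y_1(x),\partial^\beta y_1(x))$ at these points.

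By Lemma 2.5, $T_j$ is a projection of the zero set of a controlled term; the conditions $\tau_j\le\epsilon_j$ and $J_j\ne0$ each require one extra variable. By Lemmas 7.3 and 7.2, the set
$$T=\chi^{-1}\bigl(\lim_j\overline{\chi(T_j)}\bigr)$$
is controlled. We claim that, for generic $x\in U$,
$$(x,\varphi(x),z)\in T\iff z=\partial^\beta\varphi(x). \tag{9.1}$$

*Step 3: Proof of (9.1).* The data $(N_j,J_j)$ lie in finitely many definable families. Cell decomposition with parameters gives closed sets $B_j\subseteq\mathbb R^n$ of dimension less than $n$, again from finitely many families, with the following property. Over each open cube that misses $B_j$, the set $N_j$ is a finite union of graphs of smooth solutions $y(x)$ with $J_j\neq0$, and each derivative of $y_1$ of order at most $r+2$ has constant sign. Apply Theorem 3.5 to $\overline{\chi(B_j)}$. It shows that a generic point has a neighborhood that misses $B_j$ for all large $j$.

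Fix a generic $x_0\in U$. Choose a small open cube $V\ni x_0$ of this kind and a bounded open interval $L$ such that $\varphi$ is continuous on $\overline V$, $\varphi(\overline V)\subseteq L$, and $S$ agrees with $\Gamma$ in $\overline V\times\overline L$. Then
$$\sup\bigl\{|y_1-\varphi(x)|:(x,y)\in K_j,\ x\in\overline V,\ y_1\in\overline L\bigr\}\longrightarrow0. \tag{9.2}$$
In particular, for large $j$, no point of $K_j$ over $\overline V$ has $y_1\in\partial L$.

Minimize $\tau_j(x_0,y)-\langle c_j,y\rangle$ on the compact set $\{y:(x_0,y)\in K_j,\ y_1\in L\}$. This set contains a zero of $\tau_j$, where the value is less than $\epsilon_j/2$. Where $\tau_j=\epsilon_j$, the value exceeds $\epsilon_j/2$. So the minimum is interior, and it gives a point of $N_j$.

Thus $N_j$ has at least one branch over $V$ with $y_1\in L$. By (9.2), the first coordinates of all such branches converge uniformly to $\varphi$.

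If a function of one variable is bounded by $C$ and has a monotone derivative, then the derivative is bounded by $2C/\delta$ at distance $\delta$ from the endpoints. By the sign conditions and induction, the derivatives of order at most $r+1$ of these functions $y_1$ are locally bounded, uniformly in $j$. By the Arzelà–Ascoli theorem, the convergence holds locally in $C^r$. This proves (9.1).

*Step 4: The exact domain.* The set $\{(x,z):x\in U,\ (x,\varphi(x),z)\in T\}$ is controlled. Let $U_\beta$ be the open set of points near which it is the graph of a continuous function, and call that function $\varphi_\beta$. Both are controlled. By (9.1), $U_\beta$ is dense in the interior of $U$, and $\varphi_\beta=\partial^\beta\varphi$ generically.

The function $\varphi$ is $C^r$ near an interior point $x$ of $U$ if and only if it is continuous near $x$ and all $\varphi_\beta$ with $1\le|\beta|\le r$ extend continuously to a neighborhood of $x$. Necessity follows from density. For sufficiency, note that almost every line parallel to an axis meets the nongeneric set in finitely many points. On such lines, the fundamental theorem of calculus relates the extensions of consecutive orders. By continuity it does so on all lines parallel to an axis.

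This describes the $C^r$ locus as an intersection of $\operatorname{poly}_n(r)$ controlled sets. Over this locus, the graph of $\partial^\beta\varphi$ is the closure of the graph of $\varphi_\beta$, so it is controlled. Taking $r=|\beta|$ finishes the proof. ∎

## Appendix A. Necessity of the growth condition

**Proposition A.1.** *Let $\mu$ be a weight that violates (1.1) for every $a$. There is a $\mu$-smooth function $f_0:I\to\mathbb R$ such that $\mathbb R_{f_0+b\xi}$ is not sharply o-minimal, for any $b\in[0,1]$ and any value of $\xi$.*

*Proof.* Choose $j_1<j_2<\cdots$ with $\log\mu_{j_r}/\log j_r\to\infty$, and put
$$k_r=\lfloor\mu_{j_r}^{1/2}\rfloor,\qquad\epsilon_r=\frac{\mu_1\cdots\mu_{j_r}}{(2\mu_{j_r})^{j_r}}.$$
Then $\epsilon_r\to0$ and $\log(1/\epsilon_r)=k_r^{o(1)}$. After thinning the sequence, we may assume that $k_{r-1}=k_r^{o(1)}$ and $\sum_{s>r}\epsilon_s\le\epsilon_r/3$.

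Let $f_0=\sum_r\epsilon_rT_{k_r}$, where $T_k$ is the Chebyshev polynomial. By (1.2) and the monotonicity of $\mu$,
$$\epsilon_r\|T_{k_r}^{(i)}\|\le\epsilon_r\mu_{j_r}^i\le2^{-j_r}\mu_1\cdots\mu_i .$$
So $f_0$ is $\mu$-smooth.

A Taylor polynomial of degree $O(\log(1/\epsilon_r))$ approximates $b\xi$ within $\epsilon_r/3$. Hence, for $f=f_0+b\xi$, there is a polynomial $P_r$ of degree $k_r^{o(1)}$ with
$$\|f-P_r-\epsilon_rT_{k_r}\|\le2\epsilon_r/3.$$
The set $\{f>P_r\}$ has at least $k_r/2$ components. In a sharply o-minimal structure it would have bounded format and degree $O(\deg P_r)$, which contradicts Definition 3.1(4). ∎
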